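# Almost existence of closed characteristics in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be a compact connected regular energy level of a smooth Hamiltonian on any symplectic four-manifold. We prove that almost every nearby level carries a periodic orbit, unless $Y$ is a principal circle bundle over $T^2$ and the symplectic class is irrational on $Y$. Every such exception occurs. It follows that a $C^\infty$-generic nowhere vanishing volume-preserving vector field on any closed three-manifold has a periodic orbit. The proof develops an idea of Kutluhan and Taubes in Seiberg–Witten Floer theory.

## 1. Introduction

Let $Y$ be a closed connected three-manifold, and let $\omega=dt\wedge\nu_t+\mu_t$ be a smooth symplectic form on $(-1,1)\times Y$. Thus
$$d\mu_t=0,\qquad \partial_t\mu_t=d\nu_t,\qquad \nu_t\wedge\mu_t>0,$$
where the last condition orients $Y$. Every Hamiltonian system with two degrees of freedom has this form near a compact connected regular level. The periodic orbits of energy $t$ are the *closed characteristics* of $\mu_t$, that is, the closed leaves of $\ker\mu_t$. The *almost existence problem* asks whether almost every level has one; see [Gi, OP].

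The class $[\mu]\in H^2(Y;\mathbb R)$ of $\mu_t$ does not depend on $t$. Call a class *rational* if it is a real multiple of an integral class; in particular, zero is rational. By a *nilmanifold* we mean the total space of a principal circle bundle over $T^2$, including $T^3$.

**Theorem 1.** *Unless $Y$ is a nilmanifold and $[\mu]$ is irrational, $\mu_t$ has a closed characteristic for almost every $t$. Conversely, every irrational class on a nilmanifold arises from a symplectic form for which no $\mu_t$ has a closed characteristic.*

**Corollary 2.** *Let $(X,\omega)$ be a symplectic four-manifold with $[\omega]$ rational, and let $H:X\to\mathbb R$ be smooth and proper. For almost every $c$, each component of $H^{-1}(c)$ carries a nonconstant periodic orbit.*

This covers all exact symplectic four-manifolds, all twisted cotangent bundles of closed surfaces, the standard $T^4$, and all projective surfaces with a Fubini–Study form.

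**Corollary 3.** *Fix a volume form on a closed three-manifold. Among smooth nowhere vanishing divergence-free vector fields, those with a periodic orbit contain a $C^\infty$-open and dense set.*

### Previous results

Almost existence in $\mathbb R^{2n}$ is due to Hofer–Zehnder and Struwe [HZ, St]. It holds near any hypersurface having a neighbourhood of finite Hofer–Zehnder capacity [MS]. The known general criteria use global features of the ambient manifold, such as displaceability [Sc] or a supply of holomorphic curves [Lu, FH]. In $\mathbb R^4$, Prasad obtains two orbits on almost every level [Pr]. Zehnder gave a counterexample with $Y=T^3$ and an irrational class [Ze].

Without ambient hypotheses, closed characteristics were known for contact-type levels, by Taubes [T1]. They were also known for stable levels other than torus bundles, by Hutchings–Taubes and Rechtman [HT, Re]; see [CR] for a refinement. For a general exact $\mu$ of nonzero helicity, Taubes proved that the flow is not uniquely ergodic [T4], which does not produce a periodic orbit.

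The approximation in Corollary 3 was known in the $C^1$ topology [PR]. In the $C^\infty$ topology it was recently proved, together with equidistribution, for geodesible vector fields by Cardona, Edtmair and Prasad [CEP].

Theorem 1 needs no ambient hypothesis and no stability. To my knowledge it is new even for $Y=S^3$, as is Corollary 3. The horocycle flow shows that "almost every" cannot be replaced by "every" [Gi]. We do not claim that periodic orbits are generically dense.

### Method

Kutluhan and Taubes [KT] consider a symplectic form on $S^1\times Y$ and perturb the Seiberg–Witten equations on each slice by $r\mu_t$. Their key observation is that the $t$-derivative of a normalized min-max action is comparable to $-L$, where $L$ is the total curvature of the selected solution. Integrating around $S^1$ bounds $L$ for most $t$, and bounded $L$ gives closed characteristics as $r\to\infty$. This is akin to Struwe's monotonicity argument [St].

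On an interval, the total change of action has no evident bound independent of $r$. We obtain one by varying $r$ and $t$ together. A spectral flow estimate (Proposition 6) shows that increasing $t$ at unit speed outweighs changing $r$ at speed $r^{1+\varepsilon}$. The equation $\dot r=r^{1+\varepsilon}$ blows up in finite time. Hence a short $t$-interval suffices to travel from a fixed $r_0$ to an arbitrarily large $R$, and another suffices to return. This excursion replaces the circle.

### The elementary assertions

*The converse in Theorem 1.* On $T^3$, represent the class by a constant form $\mu$. On a nontrivial circle bundle with connection form $\vartheta$, represent it by $\mu=(A\,dx+A'dy)\wedge\vartheta$. Irrationality excludes closed characteristics in both cases. There is a closed 1-form $\nu$ with $\nu\wedge\mu\ne0$, and we take $\omega=dt\wedge\nu+\mu$.

*The corollaries.* Corollary 2 follows from Theorem 1 and Sard's theorem. For Corollary 3, let $\mu$ be the contraction of the vector field with the volume form. After a small perturbation, $[\mu]$ is rational. Choose $\nu$ with $\nu\wedge\mu>0$ and apply Theorem 1 to $\mu+d(t\nu)$ near $t=0$. This gives density. A closed orbit can be made nondegenerate by a small exact perturbation in a flow box, and it then persists.

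## 2. The equations

Fix a metric and a spin$^c$ structure $\mathfrak s$, with spinor bundle $\mathbb S$. Write $c_1$ for its real first Chern class. Our Clifford convention is
$$cl(\xi)cl(\xi')=-\langle\xi,\xi'\rangle-cl(*(\xi\wedge\xi')).$$
Fix a connection $\mathbb A_0$ on $\det\mathbb S$ with harmonic curvature. A configuration is a pair $x=(a,\Psi)$, where the real 1-form $a$ stands for $\mathbb A=\mathbb A_0-2ia$. Put
$$B=\tfrac i2F_{\mathbb A}=B_0+da,\qquad D_a=D_0-i\,cl(a),\qquad \langle q(\Psi),\xi\rangle=\langle\Psi,-i\,cl(\xi)\Psi\rangle .$$
Then $[B]=\pi c_1$ and $|q(\Psi)|=|\Psi|^2$. Define
$$CS(x)=\tfrac12\int a\wedge(da+2B_0),\qquad L(x)=1+\int|B|.$$

For a closed 2-form $\eta$, the perturbed Chern–Simons–Dirac functional is
$$\mathcal L_\eta(x)=CS(x)-\int a\wedge\eta+\int\langle\Psi,D_a\Psi\rangle .$$
Its gradient for the metric $\|\dot a\|^2+2\|\dot\Psi\|^2$ is $G_\eta=(*(B-\eta)+q(\Psi),\,D_a\Psi)$.

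Throughout, $\mathcal U$ is a small convex $C^\infty$-open neighbourhood of $\mu_0$ among closed forms in the class $[\mu]$. A *parameter* is a pair $p=(r,\mu)$ with $\mu\in\mathcal U$ and $r\ge r_1$, where $r_1$ is large. A *solution* is a critical point of the *action*
$$\mathcal A_p=r^{-1}\mathcal L_{r\mu}.$$
With $\psi=r^{-1/2}\Psi$, the equations are those of [KT, (3.1)]:
$$*B=r(*\mu-q(\psi)),\qquad D_a\psi=0. \tag{1}$$
Along a path $p(\tau)$ with $\dot\mu=d\nu$, every solution satisfies
$$(\partial_\tau\mathcal A_{p(\tau)})(x)=-\frac{\dot r}{r^2}\,CS(x)-\int\nu\wedge(B-B_0). \tag{2}$$

The extended Hessian acts on $(\Omega^1\oplus\Omega^0)\oplus C^\infty(\mathbb S)$ by
$$\mathcal H_{(a,\Psi)}=\begin{pmatrix}\mathcal S&\mathcal T^*\\ \mathcal T&D_a\end{pmatrix},$$
where $\mathcal S(\dot a,g)=(*d\dot a-dg,-d^*\dot a)$ and $\mathcal T(\dot a,g)=-i(cl(\dot a)+g)\Psi$. Let $\mathrm{sf}(x)$ be the real spectral flow from $\mathcal H_{(0,0)}$ to $\mathcal H_x$, counting zero eigenvalues as positive. By the index theorem, $CS-2\pi^2\mathrm{sf}$ is gauge invariant.

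Let $v$ be the unit vector field dual to $*\mu/|\mu|$; it spans $\ker\mu$. Split $\mathbb S=E\oplus E'$ into the $+i$ and $-i$ eigenbundles of $cl(v)$, and write $\psi=(\alpha,\beta)$. The *canonical* spin$^c$ structure is the one with $E$ trivial.

We quote three analytic results. Here and in Section 3, constants are independent of $p$ and of the solution.

**(Q1)** [KT, Lemmas 4.1 and 4.2]; compare [T4, Lemma 3.1]. Every solution satisfies
$$|\alpha|^2\le|\mu|+Cr^{-1},\qquad |\beta|^2\le Cr^{-1}(|\mu|-|\alpha|^2)+C'r^{-2},$$
$$|\nabla\alpha|\le Cr^{1/2},\qquad|\nabla\beta|\le C.$$

**(Q2)** [KT, Proposition 3.2 and its proof]. For a suitable constant $\kappa$, call a solution *trivial* if $|\psi|\ge|\mu|^{1/2}-\kappa^{-1}$ everywhere. If $\mathfrak s$ is not canonical, there is no trivial solution. If it is canonical, there is exactly one up to gauge. That solution is nondegenerate, satisfies $|\psi|\ge|\mu|^{1/2}-\kappa r^{-1/2}$, and has $|a|\le C$ in a suitable gauge.

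These two results are stated in [KT] for slices of $S^1\times Y$. Their proofs take place on a single slice. They use only that $\mu$ is closed, bounded in $C^3$, and bounded away from zero.

**(Q3)** [T3, Theorem 2]. There is $\delta\in(0,\frac12)$ with the following property. If $|B|\le Cr$ and $|\nabla B|\le Cr^{3/2}$, the complex spectral flow from $D_0$ to $D_a$ is $CS/4\pi^2+O(r^{2-\delta})$.

By (Q1), every solution satisfies the hypotheses of (Q3).

## 3. Estimates for solutions

Write $*B=b\,v^\flat+W$ with $W\perp v^\flat$. By (1), we have $b=r(|\mu|-|\alpha|^2+|\beta|^2)$ and $|W|=2r|\alpha||\beta|$. So (Q1) gives
$$b\ge-C,\qquad |W|^2\le C(1+|B|),\qquad |B|\le Cr. \tag{3}$$
Consequently, wherever a 1-form $\nu$ is bounded and $\nu(v)$ has a positive lower bound,
$$\nu\wedge B\ge(c|B|-C)\,\mathrm{vol}. \tag{4}$$
The positive constants depend on those two bounds.

Take $\nu=\nu_0$ in (4) and integrate by parts. By (Q2), trivial solutions have $L\le C$.

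The next lemma is a form of Taubes's convergence theorem [T1], [KT, Proposition 3.1]. We give a direct proof.

**Lemma 4.** *Let $\mathcal K\subset\mathcal U$ be a compact set of forms without closed characteristics, and let $T>0$. There is a neighbourhood $\mathcal V$ of $\mathcal K$ such that, for all sufficiently large $r$, every nontrivial solution with $\mu\in\mathcal V$ has $L>T$.*

*Proof.* Otherwise there are nontrivial solutions with $L\le T$, $r_n\to\infty$ and $\mu_n\to\mu\in\mathcal K$. By (3), along a subsequence, $b_n\mathrm{vol}$ converges weakly to a finite signed measure $\mathfrak m\ge-C\,\mathrm{vol}$, and $W_n$ converges weakly in $L^2$ to some $W$. Since $dB_n=0$,
$$\int v(\phi)\,d\mathfrak m+\int\langle W,d\phi\rangle=0\qquad\text{for all }\phi\in C^\infty(Y).$$

Take a flow box with coordinates $(z,y)\in\mathbb R\times\mathbb R^2$ and $v=\partial_z$. Put $\phi=\phi_0(z)\chi(y/\rho)$, where both factors have compact support and $\chi(0)=1$. As $\rho\to0$, the norm $\|d\phi\|_{L^2}$ stays bounded and the volume of the support tends to zero. The second integral therefore tends to zero, and we get $\int_{\{y=0\}}\phi_0'\,d\mathfrak m=0$. Thus the restriction of $\mathfrak m$ to any orbit of $v$ is a constant multiple of arclength.

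By nontriviality, $u_n=|\mu_n|-|\alpha_n|^2$ is at least $\kappa^{-2}$ somewhere. The $E$-component of the Dirac equation gives $|\nabla_{v_n}\alpha_n|\le C(|\nabla\beta_n|+|\psi_n|)\le C$. Hence $|v_n(u_n)|\le C$, while $|du_n|\le Cr_n^{1/2}$. It follows that $b_n\ge r_nu_n\ge cr_n$ on a tube of radius $cr_n^{-1/2}$ about an orbit segment of fixed length.

A subsequence of these segments converges to an orbit segment of $v$. Since $b_n\ge -C$, that segment has positive $\mathfrak m$-measure. As $\mathfrak m$ is finite, the whole orbit has finite length. It is therefore closed, a contradiction. ∎

We need the Cwikel–Lieb–Rozenblum inequality with a constant independent of the connection. The following proof is Rumin's method, as presented in [Fra].

**Lemma 5.** *Let $\nabla$ be a metric connection on a bundle of fixed rank over $Y$, and let $V\ge0$. A space of sections on which $\|\nabla\xi\|^2+\|\xi\|^2\le\int V|\xi|^2$ has dimension at most $C\int V^{3/2}$.*

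*Proof.* Let $P=\nabla^*\nabla+1$. Kato's inequality gives $\operatorname{tr}e^{-sP}(y,y)\le Cs^{-3/2}$. Hence $\operatorname{tr}1_{P\le\lambda}(y,y)\le C\lambda^{3/2}$, and dyadic summation gives $\operatorname{tr}(P^{-1}1_{P\le\lambda})(y,y)\le C\lambda^{1/2}$.

Take $\xi_1,\dots,\xi_N$ in the space with $P^{1/2}\xi_j$ orthonormal, and set $\varrho=\sum|\xi_j|^2$. Bessel's inequality gives $\sum|1_{P\le\lambda}\xi_j|^2\le C\lambda^{1/2}$ pointwise. Therefore
$$N=\int_0^\infty\sum_j\|1_{P>\lambda}\xi_j\|^2d\lambda\ge\int_Y\int_0^\infty(\varrho^{1/2}-C\lambda^{1/4})_+^2\,d\lambda=c\int\varrho^3 .$$
Finally, $N\le\int V\varrho\le C\|V\|_{3/2}N^{1/3}$. ∎

The next proposition is the main estimate. For contact forms, Taubes proved a related bound by another method [T2]. The final interpolation follows [T1] and [T4, (4.5)].

**Proposition 6.** *Put $\varepsilon=\delta/14$. Every solution satisfies*
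$$\dim\ker\mathcal H_x\le Cr^{1/2}L,\qquad |CS(x)-2\pi^2\mathrm{sf}(x)|\le Cr^{1-2\varepsilon}L .$$

*Proof.* Put $Q=r^{1/2}L$. The Weitzenböck formula gives $\int|\nabla\psi|^2\le CL$. Since $|B|+|\nabla\psi|^2\le Cr$, we have $L\le Cr$ and
$$\int(1+|B|+|\nabla\psi|^2)^{3/2}\le CQ. \tag{5}$$

We use the following consequence of eigenvalue perturbation. If a self-adjoint operator is changed by an operator of norm at most $\lambda$, the absolute spectral flow is at most the number of its eigenvalues in $[-\lambda,\lambda]$.

*Step 1: the connection.* Cover $Y$ by finitely many charts, each with a coordinate $z$ such that $dz(v)\ge c$ for all $\mu\in\mathcal U$. Let $\chi\ge0$ be a fixed cutoff function in one of them. By Stokes' theorem,
$$\Big|\int_{z=z_0}\chi B\Big|=\Big|\int_{z\le z_0}d\chi\wedge B\Big|\le CL.$$
Integrate over an interval of values of $z_0$ and apply (4) to $dz$. This shows that the integral of $|B|$ over any ball of radius $\rho$ is at most $C\rho L$. It is also at most $Cr\rho^3$.

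Choose a gauge with $d^*a=0$ and bounded harmonic part. The Green's function and a dyadic decomposition give
$$|a(y)|\le C+C\int\frac{|B|}{\operatorname{dist}(y,\cdot)^2}\le C+C\sum_{\rho\in2^{\mathbb Z}}\min(r\rho,L/\rho)\le C(rL)^{1/2}.$$
In this gauge, $|CS|\le Cr^{1/2}L^{3/2}\le Cr^{5/6}L^{7/6}$.

*Step 2: from $\mathcal H_{(0,0)}$ to $\mathcal H_{(a,0)}$.* Only the Dirac operator changes. By the Weitzenböck formula, Lemma 5 and (5), each $D_{sa}$ with $0\le s\le1$ has at most $C(Q+\lambda^3)$ eigenvalues in $[-\lambda,\lambda]$. Take $\lambda=Q^{1/3}$ and divide $[0,1]$ into at most $1+\|a\|_\infty/\lambda$ steps. The absolute spectral flow is at most
$$CQ+C(rL)^{1/2}Q^{2/3}\le Cr^{5/6}L^{7/6}.$$

*Step 3: from $\mathcal H_{(a,0)}$ to $\mathcal H_x$.* Consider $\mathcal H_s=\mathcal H_{(a,s\psi)}$ for $0\le s\le r^{1/2}$. We have $\mathcal T^*\mathcal T=2s^2|\psi|^2$ and $\mathcal T\mathcal T^*=2s^2|\psi|^2$. The Clifford relation gives
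$$\sum_j cl(e_j)\big(cl(\nabla_j\dot a)+\partial_jg\big)=d^*\dot a-cl(*d\dot a-dg).$$
So $D_a\mathcal T+\mathcal T\mathcal S$ has order zero and is bounded by $Cs|\nabla\psi|$. Hence
$$\|\mathcal H_s\xi\|^2\ge\|\nabla\xi\|^2+\int\big(2s^2|\psi|^2-Cs|\nabla\psi|-C|B|-C\big)|\xi|^2 .$$
Let $m>0$ be a lower bound for $|\mu|$ on $\mathcal U$. By (1), $|\psi|^2\ge m-|B|/r$. Using $s^2\le r$ and Young's inequality, we obtain
$$\|\mathcal H_s\xi\|^2\ge\|\nabla\xi\|^2+ms^2\|\xi\|^2-C\int(1+|B|+|\nabla\psi|^2)|\xi|^2 .$$

By Lemma 5 and (5), $\mathcal H_s$ has at most $CQ$ eigenvalues of absolute value at most $(1+ms^2)^{1/2}$. This proves the kernel bound. Since $\|\partial_s\mathcal H_s\|\le C$, we may take steps of size $c(1+s)$. The spectral flow of this family is therefore $O(Q\log r)$.

*Step 4.* Steps 1–3 bound the gauge-invariant quantity $|CS-2\pi^2\mathrm{sf}|$ by $Cr^{5/6}L^{7/6}$. Step 3 and (Q3) bound it by $Cr^{2-\delta}$. It is therefore at most
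$$C\big(r^{5/6}L^{7/6}\big)^{6/7}\big(r^{2-\delta}\big)^{1/7}=Cr^{1-\delta/7}L.\qquad∎$$

## 4. Filtered Floer complexes

We work in one of two settings.

* **Exact.** Here $[\mu]=c_1=0$. We assume that the helicity $\mathrm{Hel}(\mu)=\int\lambda\wedge d\lambda$, where $d\lambda=\mu$, is bounded away from zero on $\mathcal U$.
* **Non-exact.** Here $[\mu]\ne0$. We take $r_1$ so large that $r[\mu]\ne\pi c_1$ for $r\ge r_1$. There are then no reducible solutions.

### 4.1 The complexes

Let
$$\Gamma=H^1(Y;\mathbb Z)/\{\gamma:\gamma\cup c_1=\gamma\cup[\mu]=0\},\qquad\Gamma_0=\{\gamma\in\Gamma:\gamma\cup c_1=0\}.$$
Let $\widetilde{\mathcal B}$ be the space of $L^2_1$ configurations modulo the gauge transformations whose class vanishes in $\Gamma$. From now on, solutions are points of $\widetilde{\mathcal B}$.

The functions $CS$, $\mathrm{sf}$ and $\mathcal A_p$ are defined on $\widetilde{\mathcal B}$. A deck transformation $\gamma\in\Gamma$ changes $\mathrm{sf}$ by the even integer $\gamma\cup c_1$. It changes $\mathcal L_{r\mu}$ by the *period* $2\pi\gamma\cup(\pi c_1-r[\mu])$. In particular, $\Gamma_0$ shifts $\mathcal A_p$ by amounts independent of $p$, and these shifts embed $\Gamma_0$ in $\mathbb R$.

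We use the Kronheimer–Mrowka construction over $\mathbb F_2$ [KM, §§22, 29, 30]. It perturbs $\mathcal L_{r\mu}$ by a gauge-invariant function $f$ from a Banach space [KM, §11.6]. The norm can be chosen so that
$$\sup|f|\le\|f\|,\qquad\|\operatorname{grad}f\|_{L^2}\le C\|f\|(1+\|\Psi\|_{L^2}).$$
For each $p$ there are arbitrarily small $f$ for which the datum $(p,f)$ is *regular*, meaning that critical points and trajectories are cut out transversely.

In the non-exact setting, the generators are the critical points in $\widetilde{\mathcal B}$. In the exact setting $\Gamma=0$, and we use the complex $\hat C$ if $\mathrm{Hel}>0$ and the complex $\check C$ if $\mathrm{Hel}<0$. Positions and actions of generators always refer to their blow-downs.

Up to a fixed additive normalization, the degree of an irreducible generator is minus the spectral flow to its perturbed extended Hessian. The degree of a reducible generator is at most this number for $\hat C$, and at least this number for $\check C$, up to a constant depending only on $Y$. See [KM, §14.4] and [T1, §3].

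The action of a generator $x$ is $\ell(x)=r^{-1}(\mathcal L_{r\mu}+f)(x)$. The group $C_k(p,f)$ consists of sums of degree $k$ generators having finitely many terms above each action level. For a chain $y$, let $\ell(y)$ be the largest action of a term, with $\ell(0)=-\infty$. The differential does not increase $\ell$. Each $C_k$ is finite dimensional over the Novikov field $\Lambda$ of $\Gamma_0$; if $\Gamma_0=0$, then $\Lambda=\mathbb F_2$.

If $\mathfrak s$ is canonical, (Q2) and the implicit function theorem give a continuous family $e(p)\in\widetilde{\mathcal B}$ of trivial solutions. Its degree is constant, and we normalize it to be $0$. All trivial solutions then have even degree.

Let $\mathrm{Crit}_k(p)$ be the set of limits of degree $k$ generators for regular data $(p_n,f_n)\to(p,0)$. Its graph over the parameter space is closed. It contains a trivial solution only if that solution has degree $k$.

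By compactness [KM, §§10.7, 11.6], any such sequence of generators subconverges modulo $\Gamma$, together with the Hessians. Because the degree is fixed, it subconverges modulo $\Gamma_0$. The same holds for sequences in $\mathrm{Crit}_k(p_n)$ with $p_n\to p$. We refer to this as *compactness modulo $\Gamma_0$*.

**Lemma 7.** *For each $k$ there is $C_k'$ such that, for all sufficiently large $r$ and all $\mu\in\mathcal U$,*
$$|CS(x)|\le C_k'\,r^{1-2\varepsilon}L(x)\qquad\text{for }x\in\mathrm{Crit}_k(r,\mu).$$

*Proof.* If $x$ is irreducible, then $|k+\mathrm{sf}(x)|\le\dim\ker\mathcal H_x+C$. Proposition 6 gives the claim.

A reducible $x$ occurs only in the exact setting, and has $CS=\frac12r^2\mathrm{Hel}(\mu)$. By Proposition 6,
$$\mathrm{sf}(x)=r^2\mathrm{Hel}(\mu)/4\pi^2+O(r^{2-2\varepsilon}),\qquad\dim\ker\mathcal H_x=O(r^{3/2}).$$
If $\mathrm{Hel}>0$, all generators of $\hat C$ converging to $x$ thus have degree at most $-cr^2$. If $\mathrm{Hel}<0$, all generators of $\check C$ converging to $x$ have degree at least $cr^2$. So $x\notin\mathrm{Crit}_k$ for large $r$. ∎

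### 4.2 The solution set

In the rest of Section 4, constants may depend on $p$.

In $\|G_\eta\|^2$, the Weitzenböck formula cancels the cross term between $B$ and $q(\Psi)$. This gives
$$\|B\|_2^2+\|\Psi\|_4^4+\|\nabla_a\Psi\|_2^2\le C(1+\|G_\eta\|^2). \tag{6}$$
A sequence with $\|G_\eta\|\to0$ is therefore bounded in $L^2_1$ in a suitable Coulomb gauge. A subsequence converges in $L^4$, and then in $L^2_1$ by ellipticity. Thus the Palais–Smale condition holds modulo gauge.

Call a path of parameters *analytic* if $r(\tau)$ is real analytic and $\mu(\tau)$ is affine. Write $\mathcal A_\tau=\mathcal A_{p(\tau)}$.

**Lemma 8.** *The solution set of a parameter is locally connected, and the action is constant on its components. Along an analytic path, suppose that solutions $x_n$ at times $\tau_n\ne\tau_*$ satisfy $(\tau_n,x_n)\to(\tau_*,x)$. Then*
$$\frac{\mathcal A_{\tau_n}(x_n)-\mathcal A_{\tau_*}(x)}{\tau_n-\tau_*}\longrightarrow(\partial_\tau\mathcal A)_{\tau_*}(x).$$

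*Proof.* On the slice $d^*a=0$, the gradient is an analytic Fredholm map from $L^2_1$ to $L^2$. Lyapunov–Schmidt reduction identifies the set of solutions $(\tau,x)$ locally with a finite-dimensional real analytic set on which $\mathcal A$ is analytic. The same holds at fixed $\tau$. Analytic sets are locally connected by piecewise analytic arcs, which proves the first assertion.

Suppose that the difference quotients stay more than $\zeta>0$ away from the asserted limit. This is a semianalytic condition. The curve selection lemma [Ło] gives an analytic arc of solutions starting at $(\tau_*,x)$ on which it holds, with $\tau\ne\tau_*$, away from the initial point. Near that point $\tau$ is monotone along the arc, and $d\mathcal A=(\partial_\tau\mathcal A)\,d\tau$. Integration gives a contradiction. ∎

Call $p$ *tame* if every component of its solution set in $\widetilde{\mathcal B}$ is compact. Call $r$ *ordinary* if no nonzero element of $\Gamma$ has period zero. All but countably many $r$ are ordinary.

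**Lemma 9.** *If $r$ is ordinary, every $(r,\mu)$ is tame. Moreover, there are arbitrarily $C^\infty$-small 1-forms $\sigma$ such that all parameters $(r,\mu_0+d\sigma+\theta\,d\nu_0)$ are tame.*

*Proof.* Each component $Z$ covers a compact component of the solution set modulo all gauge transformations. The deck group is the stabilizer of $Z$. Its elements have period zero, because the action is constant on $Z$. This proves the first assertion.

Now let $r$ be one of the countably many other values. We are then in the non-exact setting, so all solutions are irreducible. We use the standard transversality theorem for exact perturbations ([Frø], [T1, §3]): with $\sigma$ as an additional variable, in a suitable Banach space of smooth forms, the equations are transverse modulo gauge.

By Sard–Smale, for generic $\sigma$ and each of these $r$, the pairs $(\theta,x)$ with $\theta\in\mathbb R$ and $x$ a solution modulo all gauge transformations form a transversely cut out analytic 1-manifold. The function $\theta$ is proper and analytic on it.

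Suppose that $\theta$ is constant on a component. That component is a circle. By transversality, its tangent spans the kernel of the Hessian and pairs nontrivially with the $\theta$-derivative of the gradient. Thus the gauge-invariant function $\int a\wedge d\nu_0$ has no critical point on the circle, which is impossible. So every fibre of $\theta$ is finite, and the parameters are tame. ∎

### 4.3 Continuation

Changing $r$ changes the cohomology class of the perturbation. We therefore prove the energy bound needed for continuation maps; compare [KM, §31].

**Lemma 10.** *Let $p$ be tame. There are $\hbar>0$ and disjoint closed neighbourhoods $N(Z)$ of the components $Z$ of its solution set, permuted by $\Gamma$, with the following property. Given a finite range of degrees and $\epsilon'>0$, the statements below hold for all regular data in some neighbourhood of $(p,0)$.*

1. *All generators lie in $\bigcup N(Z)$.*
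2. *Any two data are related by a continuation chain map. Up to chain homotopy, these maps are unique, respect composition, and equal the identity when the data coincide. In the given degrees, the maps and homotopies raise $\ell$ by at most $\epsilon'$.*
3. *In the given degrees, suppose that $x'$ occurs in the image of a generator $x$ under a continuation map or under $\partial$. If $x$ and $x'$ lie in different sets $N(Z)$, then $\ell(x')\le\ell(x)-\hbar$.*

*Proof.* Give $\widetilde{\mathcal B}$ the quotient $L^2$ metric, for which $\Gamma$ acts properly by isometries. The components are compact and finite in number modulo $\Gamma$. So their mutual distances are at least some $3\rho>0$. Let $N(Z)$ be the closed $\rho$-neighbourhood of $Z$. By the Palais–Smale condition, $\|G_{r\mu}\|$ is bounded below outside $\bigcup N(Z)$.

Consider a path $(\eta_s,f_s)$, constant for large $|s|$, with $[\eta_s]\in\mathbb R[\mu]$. Suppose that it stays within $\zeta$ of $(r\mu,0)$ and has total variation at most $\zeta$. Put $\mathcal L_s=\mathcal L_{\eta_s}+f_s$. By (6),
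$$\|\operatorname{grad}\mathcal L_s-G_{r\mu}\|\le C\zeta(1+\|G_{r\mu}\|).$$
For small $\zeta$, we get $\|\operatorname{grad}\mathcal L_s\|\ge c>0$ outside $\bigcup N(Z)$. This proves (1).

Let $x(s)$ be a downward gradient trajectory from $x=(a,\Psi)$ to $x'$, possibly broken, and put $\mathcal E=\int\|\dot x\|^2$. Its length outside $\bigcup N(Z)$ is at most $\mathcal E/c$. Each passage between different neighbourhoods costs energy at least $c\rho$. The neighbourhoods have uniformly bounded diameter, so the trajectory has diameter at most $C(1+\mathcal E)$. Now
$$\frac d{ds}\big[\mathcal L_s(x(s))-\mathcal L_s(x)\big]=-\|\dot x\|^2-\int(a(s)-a)\wedge\dot\eta_s+\dot f_s(x(s))-\dot f_s(x).$$
Integrating, for small $\zeta$ we obtain
$$\mathcal L_{+\infty}(x')-\mathcal L_{+\infty}(x)\le-\mathcal E+C\zeta(1+\mathcal E)\le-\tfrac12\mathcal E+C\zeta. \tag{7}$$

The difference of the two normalized action functionals is $\Gamma_0$-invariant. By compactness modulo $\Gamma_0$, it is $O_k(\zeta)$ on generators of degree $k$ when both data are within $\zeta$ of $(p,0)$. Hence
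$$\ell(x')\le\ell(x)-\mathcal E/4r+O_k(\zeta). \tag{8}$$

By (7), the trajectories from a given $x$ that end above a given action level have bounded energy. This is the bound required by the compactness theorem for cobordisms. The transversality and gluing constructions of [KM, §§24–26], applied to the product cobordism, therefore define the maps and homotopies in (2) on the completed complexes. The paths needed are nearly linear interpolations, their concatenations, and homotopies between these. All have small total variation, however long the neck.

The action estimates in (2) and (3) follow from (8), with $\hbar=c\rho/8r$. ∎

In particular, the homology groups $H_*(p)$, defined using small regular $f$, form a local system on the set of tame parameters.

When $\mathfrak s$ is canonical, we also write $e$ for the unique generator near $e(p)$. We say that a chain is *led by $e$* if it equals $e+y$ with $\ell(y)<\ell(e)$.

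**Proposition 11.** *Let $p(\tau)$ be a compact piecewise analytic path of tame parameters. Fix $k$ and a continuous function $w$ such that, on each closed piece,*
$$\partial_\tau\mathcal A_\tau(x)<w(\tau)\qquad\text{for all }x\in\mathrm{Crit}_k(p(\tau)).$$

*(a) For all sufficiently small regular perturbations at the endpoints, there is a chain map $\Phi$ inducing parallel transport along the path, such that*
$$\ell(\Phi y)\le\ell(y)+\int w\,d\tau\qquad\text{for all }y\in C_k.$$

*(b) Suppose also that the setting is non-exact, that $\mathfrak s$ is canonical, and that $\partial_\tau\mathcal A_\tau(x)<\partial_\tau\mathcal A_\tau(e)$ for all nontrivial $x\in\mathrm{Crit}_0(p(\tau))$. Then $\Phi$ can be chosen also to take chains led by $e$ to chains led by $e$.*

*Proof.* It suffices to treat one analytic piece.

(a) Fix $\tau_*$ and apply Lemma 10 at $p(\tau_*)$. For $\tau\ne\tau_*$ sufficiently close to $\tau_*$, every component $Z$ and every $x\in\mathrm{Crit}_k(p(\tau))\cap N(Z)$ satisfy
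$$\frac{\mathcal A_\tau(x)-\mathcal A_{\tau_*}(Z)}{\tau-\tau_*}<\frac1{\tau-\tau_*}\int_{\tau_*}^\tau w. \tag{9}$$
Indeed, the left side is $\Gamma_0$-invariant. A sequence of counterexamples would subconverge modulo $\Gamma_0$ to a point of $\mathrm{Crit}_k(p(\tau_*))$, contradicting Lemma 8 and the hypothesis.

Let $J(\tau_*)$ be a neighbourhood of $\tau_*$ on which (9) and Lemma 10 apply and $\int_{J(\tau_*)}|w|<\hbar$. By compactness, there is a finite partition in which each subinterval $I$ has an endpoint $\tau_*$ with $I\subset J(\tau_*)$. Choose small regular perturbations at the partition points. Let $\Phi_I$ be the continuation map across $I$ in the direction of increasing $\tau$.

Suppose that $x'$ occurs in $\Phi_Ix$, in degree $k$. We claim that
$$\ell(x')-\ell(x)<\int_Iw. \tag{10}$$
If $x$ and $x'$ lie in different neighbourhoods, this follows from Lemma 10(3). Suppose that both lie in $N(Z)$. As the perturbations tend to zero, the generator at $\tau_*$ approaches $Z$. The generator at the other endpoint $\tau$ approaches $\mathrm{Crit}_k(p(\tau))\cap N(Z)$. So (9) and compactness modulo $\Gamma_0$ give (10), uniformly, for small perturbations. Compose the maps $\Phi_I$.

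(b) Take $\epsilon'<\hbar$. Shrink $J(\tau_*)$ so that the action of $e$ varies on it by less than $\hbar/2$. By nondegeneracy, we may assume that $N(\{e\})$ contains exactly one generator for each datum. Denote these generators at the two ends of $I$ by $e$ and $e'$.

First, $e'$ occurs in $\Phi_Ie$. To see this, let $\Phi'$ be the reverse map and write $\Phi'\Phi_I=1+\partial G+G\partial$. Neither $\partial Ge$ nor $G\partial e$ contains $e$. Indeed, the intermediate generator would have odd degree and so lie outside $N(\{e\})$. Then $\partial$ would lower the action by at least $\hbar$, while $G$ raises it by at most $\epsilon'$. Thus $e$ occurs in $\Phi'\Phi_Ie$. By Lemma 10(3), the only possible intermediate generator is $e'$.

Second, we can arrange that whenever $x'$ occurs in $\Phi_Ix$ in degree zero,
$$\ell(x')-\ell(e')\le\ell(x)-\ell(e),$$
with equality only if $(x,x')=(\gamma e,\gamma e')$ for some $\gamma\in\Gamma_0$. There are three cases.

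* If $x$ and $x'$ lie in different neighbourhoods, use Lemma 10(3).
* If both lie near the same trivial solution, then $(x,x')=(\gamma e,\gamma e')$. Equality holds because the shift by $\gamma$ is independent of the parameter.
* If both lie near another component, repeat the proof of (10) with $k=0$ and $w=\partial_\tau\mathcal A_\tau(e)$. The integral of this function is the change in the action of $e$.

Choose the partition and perturbations to meet these requirements together with those of (a). Each $\Phi_I$ then preserves chains led by $e$. ∎

## 5. Proof of Theorem 1

Let $S$ be the set of $t$ for which $\mu_t$ has no closed characteristic. It is a Borel set, since having a closed characteristic of length at most $n$ is a closed condition. Suppose that $S$ has positive measure and that $(Y,[\mu])$ is not one of the stated exceptions.

Translate $t$ so that $0\in S$ is a density point of $S$. If $[\mu]=0$, then
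$$\frac d{dt}\mathrm{Hel}(\mu_t)=2\int\nu_t\wedge\mu_t>0.$$
In that case we choose the density point so that $\mathrm{Hel}(\mu_0)\ne0$.

### Step 1. The spin$^c$ structure

We choose $\mathfrak s$ so that, on any path-connected set of tame parameters, one of the following holds.

**(I)** $H_k\ne0$ for some $k$ that is not the degree of a trivial solution.

**(II)** The setting is non-exact, $\mathfrak s$ is canonical, and $H_*=0$.

*Suppose $[\mu]=0$.* Take $\mathfrak s$ torsion. Both $\hat C$ and $\check C$ have nonzero homology in infinitely many degrees [KM, §35.1]. Trivial solutions occupy at most one degree, so (I) holds.

*Suppose $[\mu]$ is rational and nonzero.* There are infinitely many $\mathfrak s$ for which $c_1$ is a positive multiple of $[\mu]$. For each of them and large $r$, the class $\pi c_1-r[\mu]$ is a negative multiple of $c_1$. Then $\Gamma_0=0$, and $H_*$ is the periodic $\mathbb Z$-graded lift of the negatively monotone Floer group.

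The comparison theorems of [KM, §31] place this group in an exact triangle with the ordinary group $HM(Y,\mathfrak s)$ and the balanced group $\overline{HM}(Y,\mathfrak s,c_b)$; compare [LT, Corollary 1.5]. The ordinary group vanishes for all but finitely many $\mathfrak s$ [KM, §3.1]. The balanced group is nonzero for every non-torsion $\mathfrak s$ and every coefficient ring ([CGPZ]; stated in this form in [CGPPZ, §2.1]). So (I) holds for some noncanonical $\mathfrak s$.

*Suppose $[\mu]$ is irrational.* Then $b_1(Y)\ge2$, and $Y$ is not a nilmanifold. As in [FV], we use finite covers. We claim that some finite cover has $b_1\ge4$. The three-manifold facts used here follow from geometrization and Agol's theorem; see [AFW].

* If $Y$ is not prime, residual finiteness shows that $\pi_1Y$ surjects onto $\mathbb Z*F$ for a nontrivial finite group $F$. Finite covers then have unbounded $b_1$.
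* If $Y$ is irreducible and $\pi_1Y$ is infinite and not solvable, finite covers again have unbounded $b_1$.
* Otherwise $Y$ is irreducible with polycyclic fundamental group. Stallings' fibration theorem makes it a torus bundle over $S^1$. Since $b_1\ge2$, the monodromy is unipotent. So $Y$ is a nilmanifold, which is excluded.

Replace $Y$ by such a cover. This changes neither $S$ nor the fact that $[\mu]\neq0$.

By Meng–Taubes [MT], the sum of the Seiberg–Witten invariants $SW(\mathfrak s)$ is, up to sign, the sum of the coefficients of the Alexander polynomial. For $b_1\ge3$, this polynomial lies in the $(b_1-3)$-rd power of the augmentation ideal [Tu, Chapter III]. Hence $\sum_{\mathfrak s}SW(\mathfrak s)=0$.

Since $b_1>1$, the invariant $SW(\mathfrak s)$ is the signed count of solutions for any small regular perturbation of our equations. Thus
$$\pm SW(\mathfrak s)=\sum_k(-1)^k\dim_\Lambda H_k,$$
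where the sum is over one period if $c_1\ne0$.

If some noncanonical $\mathfrak s$ has $SW(\mathfrak s)\ne0$, choose it; then (I) holds. Otherwise the canonical structure has $SW=0$, and we choose that one. Its homology either is nonzero in an odd degree, giving (I), or vanishes, giving (II).

### Step 2. Positive paths

Choose a bounded convex $C^0$-open neighbourhood $\mathcal N$ of $\nu_0$, and take $\mathcal U$ small, so that $\nu(v)$ has a positive lower bound for $\nu\in\mathcal N$ and $\mu\in\mathcal U$. By (4), there are $c_0,C_0>0$ such that every solution satisfies
$$\int\nu\wedge(B-B_0)\ge2c_0L-C_0\qquad(\nu\in\mathcal N). \tag{11}$$
Trivial solutions have bounded $L$. We may therefore enlarge $C_0$ so that they satisfy
$$c_0L+\Big|\int\nu\wedge(B-B_0)\Big|\le C_0\qquad(\nu\in\mathcal N). \tag{12}$$
Since $0\in S$, Lemma 4 lets us shrink $\mathcal U$ and increase $r_1$ so that
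$$c_0L>2C_0\quad\text{for every nontrivial solution.} \tag{13}$$

Call a piecewise analytic path of parameters *positive* if
$$\dot\mu\in d\mathcal N\qquad\text{and}\qquad|\dot r|\le r^{1+\varepsilon}.$$
Write $\mu\prec\mu'$ if $\mu'-\mu=\tau\,d\nu$ with $\nu\in\mathcal N$ and $0<\tau\le1$. The segment from $\mu$ to $\mu'$ at constant $r$ is then a positive path of duration at most $1$.

Make the following choices, in order.

1. Choose $\Delta\in(0,1)$ such that $\nu_t\in\mathcal N$, $\mu_t\in\mathcal U$ and $\mu_0+t\,d\nu_0\in\mathcal U$ for $|t|\le\Delta$.
2. Choose $t_2\in(0,\Delta)$ so small that $\mu_{t_2}\prec\mu_0+\Delta\,d\nu_0$.
3. Choose $t_1\in(0,t_2)$ and compact sets of positive measure $K_+\subset S\cap(t_1,t_2)$ and $K_-\subset S\cap(-t_2,-t_1)$. This is possible because $0$ is a density point.
4. Choose $\sigma$ as in Lemma 9, and put $m_\theta=\mu_0+d\sigma+\theta\,d\nu_0$. Take $\sigma$ and $\theta_0\in(0,\Delta)$ so small that $m_\theta\in\mathcal U$ for $|\theta|\le\Delta$, and
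$$\mu_{-t_1}\prec m_{-\theta},\qquad m_\theta\prec\mu_{t_1},\qquad\mu_{t_2}\prec m_{\Delta-\theta}\qquad(0\le\theta\le\theta_0).$$
This is possible because $\mathcal N$ is open and convex.

The strip $\Pi=\{(r,m_\theta):r\ge r_1,\ |\theta|\le\Delta\}$ consists of tame parameters. If (I) holds on $\Pi$, fix such a degree $k$. In case (II), the relevant degrees are $-1,0,1$.

Choose $r_0\ge r_1$ so large that Lemma 7 applies in the relevant degrees, with $C_k'r_0^{-\varepsilon}\le c_0$, and so that $r_0^{-\varepsilon}/\varepsilon<\theta_0$. Along any positive path with $r\ge r_0$, formula (2), Lemma 7 and (11) give
$$\partial_\tau\mathcal A_\tau(x)\le C_0-c_0L(x) \tag{14}$$
for $x\in\mathrm{Crit}_k$ in the relevant degrees. In case (II), (12) also gives
$$|\partial_\tau\mathcal A_\tau(e)|\le C_0. \tag{15}$$

Put $p_0=(r_0,m_0)$ and $p_1=(r_0,m_\Delta)$. All choices made so far are now fixed.

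### Step 3. Excursions to large $r$

Let $T>0$ be arbitrary. Apply Lemma 4 to $\{\mu_t:t\in K_-\cup K_+\}$. This gives an open neighbourhood $\mathcal V$ and an ordinary value $R>r_0$ such that nontrivial solutions over $\{R\}\times\mathcal V$ have $L>T$.

The equation $\dot r=r^{1+\varepsilon}$ carries $r_0$ to $R$ in time
$$\theta=(r_0^{-\varepsilon}-R^{-\varepsilon})/\varepsilon<\theta_0 .$$
We therefore have positive paths
$$P_-:\ (R,\mu_{-t_2})\rightsquigarrow(R,\mu_{-t_1})\to(R,m_{-\theta})\to p_0,$$
$$P_+:\ p_0\to(R,m_\theta)\to(R,\mu_{t_1})\rightsquigarrow(R,\mu_{t_2})\to(R,m_{\Delta-\theta})\to p_1 .$$
The pieces on which $r$ changes lie in $\Pi$ and satisfy $\dot\mu=d\nu_0$ and $\dot r=\pm r^{1+\varepsilon}$. The other straight arrows are segments. The wavy arrows are polygonal interpolations of $t\mapsto\mu_t$, parametrized by $t$. We take them fine enough to lie in $\mathcal V$ for $t$ near $K_\pm$.

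Each path has duration at most $5$, and consists of tame parameters by Lemma 9. Moreover, $P_+$ is homotopic through tame parameters, relative to its endpoints, to a path in $\Pi$. This is because its middle part lies in the convex set $\{R\}\times\mathcal U$.

On each path choose a continuous function $\chi$ with values in $[0,1]$, equal to $1$ at the times corresponding to $K_\pm$, and supported where the parameter lies in $\{R\}\times\mathcal V$. Set $w=C_0-c_0T\chi$. By (14), the hypothesis of Proposition 11(a) holds in each relevant degree that contains no trivial solution. Also
$$\int_{P_\pm}w\le5C_0-c_0T\,|K_\pm|, \tag{16}$$
which tends to $-\infty$ as $T\to\infty$.

### Step 4. Case (I) is impossible

Fix a nonzero class $\mathfrak z_0\in H_k(p_0)$. Let $\mathfrak z_1\in H_k(p_1)$ be its parallel transport in $\Pi$. There is a constant $M$ such that, for all small regular perturbations:

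* $\mathfrak z_0$ has a representative with $\ell\le M$;
* every representative of $\mathfrak z_1$ has $\ell\ge-M$.

For one perturbation, the second statement holds because the boundaries form a subspace of a finite-dimensional space over the complete field $\Lambda$, and so form a closed set. Lemma 10(2) makes both bounds uniform in the perturbation. The constant $M$ does not depend on $T$.

Apply Proposition 11(a) to $P_+$. By the homotopy noted in Step 3, the resulting map sends $\mathfrak z_0$ to $\mathfrak z_1$. Hence
$$-M\le M+5C_0-c_0T|K_+|.$$
This is false for large $T$.

### Step 5. Case (II) is impossible

The complex at $p_0$ is acyclic, so it has a $\Lambda$-linear contraction $h$, with $\partial h+h\partial=1$. By finite dimensionality, $h$ raises $\ell$ by at most some $M$ in degrees $-1$ and $0$. Transferring $h$ by the maps and homotopies of Lemma 10(2), we may use one $M$ for all small regular perturbations. Again, $M$ does not depend on $T$.

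Put $\bar\ell=\ell-\ell(e)$. By (13), (14) and (15), the hypothesis of Proposition 11(b) holds along both paths. Degrees $\pm1$ contain no trivial solutions. By (15), the action of $e$ changes by at most $5C_0$ along either path.

For large $T$, Proposition 11 and (16) therefore give chain maps $\Phi_\pm$ along $P_\pm$ that preserve chains led by $e$ and satisfy
$$\bar\ell(\Phi_\pm y)\le\bar\ell(y)-M-1\qquad\text{for }y\in C_{\pm1}. \tag{17}$$
We use the same perturbation at $p_0$ for both maps.

Start with the generator $e$ at the beginning of $P_-$, and put $z=\Phi_-e$. Then $z$ is led by $e$. Since $\bar\ell(\partial e)\le0$, inequality (17) gives $\bar\ell(\partial z)\le-M-1$.

Let $y=hz$. Then $\bar\ell(y)\le M$. The chain $\partial y=z+h\partial z$ is led by $e$, because $\bar\ell(h\partial z)\le-1$. It follows that $\partial\Phi_+y=\Phi_+\partial y$ is led by $e$. Therefore
$$0=\bar\ell(\partial\Phi_+y)\le\bar\ell(\Phi_+y)\le M-M-1=-1,$$
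a contradiction.

Both cases are impossible, so $S$ has measure zero. This proves Theorem 1. ∎
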